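# Optimality of the Subgradient Method Among Deterministic Methods with Subquadratic Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical lower bound $\Omega(GD/\sqrt{k})$ for minimizing a $G$-Lipschitz convex function over a ball of diameter $D$ in $\mathbb{R}^n$ holds only for $k=O(n)$ oracle calls. Beyond that point, cutting-plane methods are faster, but they store about $n^2$ bits. We prove that the same lower bound, with no logarithmic loss, holds for all $k\le cn^2/\ln^2 n$ and every deterministic method with at most $cn^2$ bits of memory, where $c>0$ is an absolute constant. The method may use exact function values and unlimited computation. This determines the deterministic trade-off between memory and oracle calls, up to logarithmic factors, for all accuracies $\epsilon\ge GD/n$: a method needs either the memory of a cutting-plane method or as many calls as the subgradient method. The proof uses a new resisting oracle that spends one dimension on $\sqrt{k}$ calls rather than on one.

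## 1 Introduction

**Motivation.** Consider the problem

$$
f^*:=\min_{x\in Q}f(x), \tag{1}
$$

where $f$ is convex and $Q\subseteq\mathbb{R}^n$ is a Euclidean ball of diameter $D$. Rodomanov, Kavis, Wu, Antonakopoulos and Cevher [1] designed a universal method whose expected error after $k$ calls to a gradient oracle with variance $\sigma^2$ is

$$
O\Bigl(\inf_{\nu\in[0,1]}\frac{L_\nu D^{1+\nu}}{k^{(1+3\nu)/2}}+\frac{\sigma D}{\sqrt{k}}\Bigr), \tag{2}
$$

where $L_\nu$ is the Hölder constant of the subgradient.

This rate is optimal in the sense of Nemirovski and Yudin [2]. For the first term, however, the lower bound requires the dimension to be at least proportional to the number of calls. Without this requirement it is false: with an exact oracle, cutting-plane methods reach any inverse-polynomial accuracy in $O(n\ln n)$ calls.

One reason to use gradient methods for $k\gg n$ is that they store a few vectors, while cutting-plane methods store a matrix. So it is natural to ask whether gradient methods are optimal *among methods that cannot store a matrix*. Woodworth and Srebro [3] posed this as an open problem for Lipschitz functions, which correspond to $\nu=0$ in (2). Subsequent work showed that some loss relative to cutting planes is unavoidable, but the lower bounds remained polynomially far from the cost of the subgradient method.

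We close this gap for deterministic methods, for up to almost $n^2$ calls.

**Contributions.**

1. We prove (Theorem 3) that every deterministic method with at most $cn^2$ bits of memory has worst-case error $\Omega(GD/\sqrt{k})$ for all $k\le cn^2/\ln^2 n$. The subgradient method attains this rate with $O(n\ln n)$ bits.

2. We deduce (Corollary 4) that the oracle complexity is $\Theta(G^2D^2/\epsilon^2)$ for every memory size between $Cn\ln n$ and $cn^2$, and every accuracy down to $GD(\ln n)/n$. At that accuracy and below, $\Omega(n^2/\ln^2 n)$ calls are necessary.

3. We show (Section 4) that the rate (2) with $\nu=0$ cannot be improved in the same range of $k$ and memory. For $\nu>0$, we prove the corresponding statement for the Hölder class enlarged by the inexactness that fast gradient methods tolerate.

**Related work.** Let $M$ denote the number of bits of memory. Marsden, Sharan, Sidford and Valiant [4] proved the first trade-off: $M\le n^{1.25-\delta}$ forces $\tilde\Omega(n^{1+4\delta/3})$ calls at inverse-polynomial accuracy. For $M\le n^{2-\delta}$, Blanchard, Zhang and Jaillet [5] obtained $\tilde\Omega(n^{1+\delta/3})$ for deterministic methods at accuracy $n^{-4}$. Chen and Peng [6] obtained $n^{1+\delta/6-o(1)}$ for randomized methods at quasi-polynomially small accuracy.

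The strongest published bounds we know of are due to Menart, Nikolov and Shamir [7]. They are $\tilde\Omega(n^2/\sqrt{M})$ for randomized methods and $\tilde\Omega(\min\{n^{1.6},n^{8/3}/M^{2/3}\})$ for deterministic ones. Our theorem raises the deterministic bound to $\tilde\Omega(n^2)$ for all $M\le cn^2$, and gives the optimal dependence on the accuracy.

For the feasibility problem with a separation oracle, Blanchard [8] showed that gradient descent is Pareto-optimal; see also [9]. These lower bounds do not transfer directly to minimization, where all the oracle's answers must come from one convex function. Enforcing this consistency is the main task of our construction. On the algorithmic side, recursive cutting-plane methods [10] save memory at very high accuracy.

We use several existing ideas. The hidden random subspace comes from [4], and the task of finding a vector correlated with a fresh direction appears in [6]. Tangent planes of a radial function were used in lower bounds for parallel optimization [11]. Handling stored information through a high moment of the success probability is familiar from time–space trade-offs [12]. Fixing the part of the stored data that is actually read is in the spirit of cell sampling [13].

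## 2 Preliminaries

### 2.1 Notation

We use the standard inner product and norm on $\mathbb{R}^n$, and write $B$ for the closed unit ball. For a subspace $U$, the orthogonal projector onto $U$ is $P_U$, and

$$
\gamma_U:=\mathcal{N}\bigl(0,\tfrac{2}{n}P_U\bigr).
$$

Thus a sample from $\gamma_U$ has norm close to $1$ when $\dim U\approx n/2$.

For a number or a vector $z$, we write $[z]$ for the result of rounding each coordinate toward zero to a multiple of $n^{-10}$. We call such objects *grid numbers* and *grid vectors*. For $z\in\mathbb{R}^n$,

$$
\|[z]\|\le\|z\|,\qquad \|z-[z]\|\le\rho:=n^{-9}.
$$

The symbols $\tilde O$ and $\tilde\Omega$ hide logarithmic factors.

### 2.2 Problem Setting

A *$G$-Lipschitz instance* of (1) consists of a convex $G$-Lipschitz function $f\colon\mathbb{R}^n\to\mathbb{R}$ and a fixed selection $f'(x)\in\partial f(x)$. At a point $x\in Q$, the oracle returns $(f(x),f'(x))$ exactly.

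**Definition 1.** A *deterministic $M$-bit method with $k$ calls* consists of an initial state $S_0\in\{0,1\}^M$ and arbitrary maps $X_i$ and $Y_i$. It runs as follows:

$$
x_i=X_i(S_{i-1})\in Q,\qquad S_i=Y_i\bigl(S_{i-1},f(x_i),f'(x_i)\bigr)\in\{0,1\}^M,\qquad i=1,\dots,k.
$$

Its output is $\bar x=X_{k+1}(S_k)\in Q$.

As in [3, 4], only the information kept between calls is restricted. The maps may depend on $n$, $k$, $G$ and $D$, and need not be computable.

The following upper bound is known [3]. We recall its proof in Appendix B.

**Proposition 2.** *For $n\ge2$, the projected subgradient method can be implemented as a deterministic $O(n\ln(nk))$-bit method with $k$ calls such that $f(\bar x)-f^*\le 3GD/(2\sqrt{k})$ on every $G$-Lipschitz instance.*

## 3 Lower Bound for Methods with Subquadratic Memory

### 3.1 Main Idea

Take $Q=B$. At each query $x_i$, we create an affine function $\ell_i$, and in the end we set $f=\max_i\ell_i$. We want three properties:

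- Queries have no small values: $\ell_i(x_i)$ is essentially nonnegative.
- Earlier answers remain valid: $\ell_i(x_s)<\ell_s(x_s)$ for $s<i$.
- There is a point $x^\circ\in B$ with $\ell_i(x^\circ)\le-\epsilon$ for all $i$.

#### 3.1.1 Classical Approach

The usual resisting oracle chooses each slope orthogonal to all queries and slopes so far, and lets the offsets decrease slowly. The normalized negative sum of the slopes then serves as $x^\circ$. Every call uses up a dimension, so the construction stops after $O(n)$ calls.

#### 3.1.2 Our Idea: How to Reuse Dimensions

Split the run into $N\approx\sqrt{k}$ phases of $N$ calls each, and fix a hidden subspace $E$ of dimension about $n/2$. In phase $j$, the slopes are essentially

$$
v_j+a.
$$

The *signal* $v_j\in E^\perp$ has norm about $1$ and is common to the whole phase. The *mask* $a\in E$ has norm about $100\sqrt{N}$ and may change with each call.

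Masks vanish on $E^\perp$. Hence every such slope has inner product of order $-N^{-1/2}$ with the normalized vector $-\sum_jv_j$. Relative to the Lipschitz constant, this is a gap of order $1/N\approx1/\sqrt{k}$.

A method that stores $E$ recovers $v_j$ from a single slope. A method that merely averages $N$ slopes is left with a mask of norm about $100$. We show that, with $cn^2$ bits, no linear combination of the queries of phase $j$ is well correlated with $v_j$. We can therefore project the signal off these queries and keep most of it.

Three difficulties remain.

*New masks must not be too large at old queries.* There are too many old queries to make the masks orthogonal to them. Instead, we draw polynomially many fresh masks in each phase and use the one that is largest at the current query. The value recorded at that query is then so high that very few future masks exceed it, and we discard those that do.

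*New signals must not be too large at old queries.* We add to the slope a tangent of the function $\lambda_j\operatorname{dist}(x,V_j)$, where $V_j$ is the span of the past signals. We also project the signal off a few old queries, until its correlation with every old query is at most $\tau$ times that query's distance to the subspace projected out. By the Cauchy–Schwarz inequality, the tangent and the signal together are then dominated by a cone of slope $\sqrt{\lambda_j^2+\tau^2}$. The loss per phase is thus *quadratic* in $\tau$. This is what allows almost $n$ phases.

*The oracle acts as an external memory.* The method can revisit old affine pieces, and their slopes depend on its own old queries. However, one phase touches only $O(N)$ old vectors. Their *contents* take $O(Nn\ln n)$ bits, which we count as extra memory. Their *addresses* take only $O(N\ln n)$ bits, which we absorb in a union bound against a success probability of $e^{-\Omega(n)}$.

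### 3.2 The Resisting Oracle

Algorithm 1 gives the construction. Phase $j$ consists of the queries $i=(j-1)N+1,\dots,jN$. During this phase, an index $s\le(j-1)N$ is called *old*.

---

**Algorithm 1.** Resisting oracle.

**Input:** an integer $N\ge1$ and a subspace $E$ of dimension $\lfloor n/2\rfloor$.

Put $\tau:=1/(4\sqrt{N})$ and $m:=n^4$. Let $\mu$ be the law of $100\sqrt{N}\,\xi$, where $\xi\sim\gamma_E$.

**For** $j=1,\dots,N$:

1. Independently draw $v_j\sim\gamma_{E^\perp}$ and $a_{j,1},\dots,a_{j,m}\sim\mu$.

2. Set
$$
K_j:=\{a\in\mathbb{R}^n:\langle a,x_s\rangle\le\omega_s\text{ for all old }s\},
$$
$$
V_j:=\operatorname{span}\{[v_1],\dots,[v_{j-1}]\},\qquad \lambda_j:=\tau\sqrt{N-j},\qquad U:=V_j.
$$

3. **For** each query $x_i$ of phase $j$:

   (a) Insert $x_i$ into $U$, that is, replace $U$ by $U+\operatorname{span}\{x_i\}$.

   (b) While $\|P_Uv_j\|\le\frac14$ and some old $s$ satisfies
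   $$
   \langle v_j-P_Uv_j,[x_s]\rangle>\tau\operatorname{dist}([x_s],U),
   $$
   insert $[x_s]$ into $U$ for the smallest such $s$.

   (c) If $\|P_Uv_j\|>\frac14$, **abort**.

   (d) Let $(u_l)$ be the Gram–Schmidt basis of $U$ obtained from $[v_1],\dots,[v_{j-1}]$ and then the inserted vectors, in order. Set $\pi_i:=\sum_l[\langle v_j,u_l\rangle]\,u_l$.

   (e) Among the indices $b$ with $a_{j,b}\in K_j$, let $b_i$ be the first that maximizes $\langle a_{j,b},x_i\rangle$. Let $\omega_i$ be the maximum value. Abort if there is no such index.

   (f) Let $e_i$ be the unit vector in the direction of $P_{V_j^\perp}x_i$, or $0$ if this vector vanishes. Set
   $$
   g_i:=\bigl[(v_j+a_{j,b_i})-\pi_i+\lambda_je_i\bigr],\qquad \ell_i(x):=\langle g_i,x\rangle-i\,n^{-7}.
   $$

   (g) Return $(\ell_r(x_i),g_r)$, where $r\le i$ is the first index that maximizes $\ell_r(x_i)$.

---

For a suitable $E$, the construction succeeds with positive probability. This gives our main result, proved in Appendix A.

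**Theorem 3.** *There is an absolute constant $c>0$ with the following property. Let $n\ge2$, $G,D>0$, and*

$$
M\le cn^2,\qquad 1\le k\le\frac{cn^2}{\ln^2 n}.
$$

*Then, for every deterministic $M$-bit method with $k$ calls, there is a $G$-Lipschitz instance of (1) on which*

$$
f(\bar x)-f^*\ge\frac{GD}{5000\sqrt{k}}.
$$

*The function $f$ is a maximum of finitely many affine functions, and the oracle returns the slope of the first active one.*

Together with Proposition 2, this determines the complexity.

**Corollary 4.** *Let $M\le cn^2$ and $0<\epsilon\le GD/4$. Every deterministic $M$-bit method that solves all $G$-Lipschitz instances to accuracy $\epsilon$ makes*

$$
\Omega\Bigl(\min\Bigl\{\frac{G^2D^2}{\epsilon^2},\ \frac{n^2}{\ln^2 n}\Bigr\}\Bigr)
$$

*calls. If also $M\ge Cn\ln n$, for a suitable absolute constant $C$, and $\epsilon\ge GD(\ln n)/n$, then the optimal number of calls is $\Theta(G^2D^2/\epsilon^2)$.*

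Deterministic cutting-plane methods need $\tilde O(n)$ calls and $\tilde O(n^2)$ bits [3, 10]. For $\epsilon\ge GD/n$, there is therefore no useful intermediate regime, up to logarithmic factors. Increasing the memory from nearly linear to $cn^2$ bits does not help, and a further polylogarithmic increase makes cutting planes available.

## 4 Consequences for Universal Methods

We first return to the setting of [1]. The oracle now returns only an unbiased estimate of a subgradient, with variance at most $\sigma^2$. The method is as in Definition 1, with this estimate as its input. Recall that $L_0$ bounds the distance between any two subgradients of $f$.

**Corollary 5.** *Let $n,M,k$ be as in Theorem 3, and let $L_0>0$ and $\sigma\ge0$. For every deterministic $M$-bit method with $k$ calls, there is a convex stochastic problem with these parameters on which*

$$
\mathbb{E}[f(\bar x)]-f^*=\Omega\Bigl(\frac{(L_0+\sigma)D}{\sqrt{k}}\Bigr).
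$$

This matches (2) at $\nu=0$.

For $\nu>0$, consider the convex functions that are Hölder smooth up to an error $\delta$:

$$
f(y)-f(x)-\langle f'(x),y-x\rangle\le\frac{L_\nu}{1+\nu}\|y-x\|^{1+\nu}+\delta,\qquad x,y\in Q. \tag{3}
$$

On this class, the fast gradient method has error $O(L_\nu D^{1+\nu}k^{-(1+3\nu)/2}+k\delta)$ [14]. Its rate is thus unaffected by an error of size

$$
\delta_k:=L_\nu D^{1+\nu}k^{-3(1+\nu)/2}.
$$

**Corollary 6.** *Let $n,M,k$ be as in Theorem 3, and let $\nu\in[0,1]$ and $L_\nu>0$. For every deterministic $M$-bit method with $k$ calls, there is a convex function satisfying (3) with $\delta=\delta_k$ on which*

$$
f(\bar x)-f^*\ge\frac{L_\nu D^{1+\nu}}{10^4\,k^{(1+3\nu)/2}}.
$$

Hence, in this range, a deterministic method with subquadratic memory can improve on the first term of (2) only by being less tolerant of inexactness than the fast gradient method. The corollaries are proved in Appendix B.

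## 5 Conclusion

For deterministic methods with at most $cn^2$ bits of memory, the subgradient rate stays optimal, up to an absolute constant, for almost $n^2$ calls. This answers the question of Woodworth and Srebro for deterministic methods at all accuracies $\epsilon\ge GD/n$, up to logarithmic factors.

The result has three limitations. First, the hard function is built along the method's trajectory, so the theorem makes no claim about randomized methods. Second, the construction needs $N\ln n$ to be a small multiple of $n$, and gives nothing beyond order $n^2/\ln^2 n$ calls at higher accuracy. Third, Corollary 6 does not cover exact Hölder smoothness with $\nu>0$. After smoothing, a single answer can combine many old slopes, and our counting argument no longer applies.

## A Proof of Theorem 3

Put

$$
N:=\lfloor\sqrt{k}\rfloor+1\le2\sqrt{k},\qquad T:=N^2\ge k+1.
$$

Translating and rescaling the queries, and rescaling the answers, changes only the maps in Definition 1. We may therefore assume that $Q=B$ and $G=202\sqrt{N}$. We extend the method to $T$ calls by letting it query its output repeatedly without changing its state. In particular, $\bar x=x_{k+1}$.

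Let $c_1$ be the constant from Lemma 10. By decreasing $c$, we may assume that $n$ exceeds any given absolute constant, since otherwise no $k$ is admissible. As $N\le2\sqrt{c}\,n/\ln n$, we may also assume that

$$
2^Mn^{40Nn}\le e^{c_1n^2},\qquad n^{112N}\le e^{c_1n/2},\qquad N\le\frac{n}{240\ln n}. \tag{4}
$$

The subspace $E$ is chosen in part iii. Parts i and ii hold for every choice.

**i. The masks.** Call the draws of phase $j$ *regular* if both of the following hold:

- **(R1)** $0.9\le\|v_j\|^2\le1.1$, and $\|a_{j,b}\|\le200\sqrt{N}$ for all $b$.
- **(R2)** For every open or closed half-space $H$ with $\mu(K_j\cap H)>1/(4T)$, some $a_{j,b}$ lies in $K_j\cap H$.

For the analysis, we also abort at the start of any phase whose draws are not regular.

Given the earlier phases, $K_j$ is fixed. The sets $K_j\cap H$ form a class of VC dimension at most $n+1$. Since $T\le n^2$ and $m=n^4$, Lemma 7 shows that the draws are regular with conditional probability $1-e^{-\Omega(n)}$.

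We claim that, until an abort,

$$
\mu(K_j)\ge1-\frac{(j-1)N}{4T}>\frac34,\qquad \omega_i\ge0, \tag{5}
$$

and that step 3(e) always finds an index.

The first bound is clear for $j=1$. Suppose it holds for $j$. By the symmetry of $\mu$, every closed half-space whose boundary contains the origin has measure at least $1/2$. Its intersection with $K_j$ has measure greater than $1/4$, so it contains a sampled mask by (R2). Thus step 3(e) finds an index, and $\omega_i\ge0$.

By the definition of $\omega_i$, no sampled mask lies in $K_j\cap\{a:\langle a,x_i\rangle>\omega_i\}$. By (R2), this set has measure at most $1/(4T)$. The set $K_{j+1}$ is obtained from $K_j$ by removing $N$ such sets. This proves (5) by induction.

**ii. Consistency of the answers.** Suppose that query $i$ of phase $j$ is answered. Let $U_i$ be the subspace $U$ at step 3(d), and put

$$
h_i:=v_j-P_{U_i}v_j,\qquad \hat g_i:=a_{j,b_i}+h_i+\lambda_je_i.
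$$

We have $\|\pi_i-P_{U_i}v_j\|\le\rho$. Also $e_i\in U_i$, $h_i\perp U_i$ and $\lambda_j\le1/4$. With (R1), these give

$$
\|g_i-\hat g_i\|\le2\rho,\qquad \|h_i+\lambda_je_i\|\le1.1,\qquad \|g_i\|\le202\sqrt{N}. \tag{6}
$$

Since $x_i\in U_i$,

$$
\langle\hat g_i,x_i\rangle=\omega_i+\lambda_j\operatorname{dist}(x_i,V_j). \tag{7}
$$

It follows from (5)–(7) that

$$
\ell_i(x_i)\ge-2\rho-Tn^{-7}\ge-2n^{-5}. \tag{8}
$$

We now prove that

$$
\langle\hat g_i,x_s\rangle\le\langle\hat g_s,x_s\rangle+2\rho\qquad\text{for all }s<i. \tag{9}
$$

Suppose first that $s$ belongs to phase $j$. Then $\langle a_{j,b_i},x_s\rangle\le\omega_s$ by the definition of $\omega_s$. Further, $\langle h_i,x_s\rangle=0$ because $x_s\in U_i$, and $\langle e_i,x_s\rangle\le\operatorname{dist}(x_s,V_j)$ because $e_i\perp V_j$. Comparing with (7) for the index $s$ gives (9).

Suppose next that $s$ belongs to a phase $j'<j$. Then $\langle a_{j,b_i},x_s\rangle\le\omega_s$ because $a_{j,b_i}\in K_j$. The loop in step 3(b) ended without an abort, so

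$$
\langle h_i,[x_s]\rangle\le\tau\operatorname{dist}([x_s],U_i).
$$

As $\|h_i\|+\tau\le2$, we obtain

$$
\langle h_i,x_s\rangle\le\tau\operatorname{dist}(x_s,U_i)+2\rho.
$$

Write $P_{V_j^\perp}x_s=\alpha e_i+y$, where $\alpha:=\langle e_i,x_s\rangle$ and $y\perp e_i$. Since $V_j\subseteq U_i$ and $e_i\in U_i$, we have $\operatorname{dist}(x_s,U_i)\le\|y\|$. Therefore

$$
\begin{aligned}
\langle h_i+\lambda_je_i,x_s\rangle
&\le\tau\|y\|+\lambda_j\alpha+2\rho\\
&\le\sqrt{\tau^2+\lambda_j^2}\,\operatorname{dist}(x_s,V_j)+2\rho\\
&\le\lambda_{j'}\operatorname{dist}(x_s,V_{j'})+2\rho.
\end{aligned}
$$

The last step uses $\tau^2+\lambda_j^2=\lambda_{j-1}^2\le\lambda_{j'}^2$ and $V_{j'}\subseteq V_j$. Together with (7), this proves (9).

By (6) and (9), $\langle g_i,x_s\rangle\le\langle g_s,x_s\rangle+6\rho$. Since $6\rho<n^{-7}$, we conclude that

$$
\ell_i(x_s)<\ell_s(x_s)\qquad\text{for all }s<i. \tag{10}
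$$

**iii. Choice of the hidden subspace.** We construct a finite family of maps that depends on the method but not on $E$.

First note that inserting $[x_s]$ at step 3(b) increases $\|P_Uv_j\|^2$ by

$$
\frac{\langle v_j-P_Uv_j,[x_s]\rangle^2}{\operatorname{dist}([x_s],U)^2}>\tau^2=\frac{1}{16N}.
$$

The denominator is positive, since the condition for insertion fails when $[x_s]\in U$. Insertions occur only while $\|P_Uv_j\|^2\le1/16$. Hence step 3(b) makes at most $N$ insertions in a whole phase, and $\dim U\le3N$ throughout.

A *script* consists of the following data:

1. A phase number $j\le N$, a number of queries $t\le N$, and a state in $\{0,1\}^M$.
2. A list of $j-1$ grid vectors, standing for $[v_1],\dots,[v_{j-1}]$.
3. A list of at most $N$ grid vectors to be inserted at step 3(b), and the number inserted at each of the $t$ queries.
4. At most $3N$ grid numbers, standing for the coefficients $[\langle v_j,u_l\rangle]$.
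5. For each of the first $t-1$ queries, a label in $\{1,\dots,N\}$ and the index of the returned piece. If that index is old, the script also contains a grid vector standing for its slope.

All grid numbers and coordinates are required to have absolute value at most $n$. Apart from the state, a script contains at most $3N$ vectors and $8N$ further numbers. Each number or coordinate has at most $n^{12}$ possible values. After padding unused entries with zeros, we see that the number of scripts is at most

$$
2^Mn^{12(3Nn+8N)}\le2^Mn^{40Nn}\le e^{c_1n^2}. \tag{11}
$$

For a script $\zeta$, define $\Phi_\zeta\colon(\mathbb{R}^n)^N\to B$ by replaying phase $j$ on inputs $y_1,\dots,y_N$, starting from the state in the script. At each query:

- Compute $x_i$ from the current state.
- Build $U$ and its basis from the queries and the vectors in the script.
- Compute $e_i$, and compute $\pi_i$ from the coefficients in the script.

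For each of the first $t-1$ queries, set $g_i=[y_p-\pi_i+\lambda_je_i]$, where $p$ is the label of that query. Then give the method the value and slope of the piece named in the script, and update its state. At the $t$-th query, output $\pi_i/\|\pi_i\|$. Output $0$ if any operation is undefined.

The map $\Phi_\zeta$ is Borel even if the method's maps are not. Indeed, it depends on its inputs only through the sequence of rounded vectors $g_i$. There are countably many such sequences, and each arises on a product of intervals.

By (11) and Lemma 10, we can fix a subspace $E$ such that, for every script $\zeta$,

$$
\mathbb{P}\Bigl(\langle\Phi_\zeta(v+a_1,\dots,v+a_N),v\rangle\ge\tfrac15\Bigr)\le e^{-c_1n}, \tag{12}
$$

where $v\sim\gamma_{E^\perp}$ and $a_1,\dots,a_N\sim\mu$ are independent.

**iv. The probability of an abort.** Condition on all draws before phase $j$, and suppose that no abort has occurred so far. This fixes the method's state, the past signals, and all old queries and slopes.

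Call a script *compatible* if it has phase number $j$, this state and these rounded signals, if its inserted vectors are rounded old queries, and if its old slopes are the actual slopes with the stated indices. A compatible script is determined by its at most $8N$ numbers and the indices of at most $N$ inserted vectors. Thus there are at most $n^{108N}$ compatible scripts. Their set does not depend on the draws of phase $j$.

Suppose that the draws of phase $j$ are regular and that the phase aborts at step 3(c). Choose distinct indices $\beta_1,\dots,\beta_N\in\{1,\dots,m\}$ that include every $b_i$ used in the phase. Record the phase as a compatible script $\zeta$, giving query $i$ the label $p$ for which $\beta_p=b_i$. The size restrictions hold by (R1) and (6).

By induction over the queries, the replay on the inputs $y_p=v_j+a_{j,\beta_p}$ reproduces the phase exactly. Its output is $\pi/\|\pi\|$, where $\pi\in U$ and $\|\pi-P_Uv_j\|\le\rho$ for the final subspace $U$. Since $\|P_Uv_j\|>1/4$,

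$$
\Bigl\langle\frac{\pi}{\|\pi\|},v_j\Bigr\rangle
=\Bigl\langle\frac{\pi}{\|\pi\|},P_Uv_j\Bigr\rangle
\ge\|\pi\|-\rho
\ge\frac14-2\rho
\ge\frac15.
$$

Thus an abort at step 3(c) implies that

$$
\langle\Phi_\zeta(v_j+a_{j,\beta_1},\dots,v_j+a_{j,\beta_N}),v_j\rangle\ge\tfrac15
$$

for some compatible $\zeta$ and some tuple $\beta$ of distinct indices.

For each *fixed* pair $(\zeta,\beta)$, the vectors involved have exactly the distribution in (12). There are at most $m^N=n^{4N}$ tuples. By the union bound and (4), the conditional probability of this abort is at most

$$
n^{112N}e^{-c_1n}\le e^{-c_1n/2}.
$$

Adding the probabilities from part i and summing over the phases, we find that the construction aborts with probability $e^{-\Omega(n)}$.

**v. A point with a small value.** Regard all signals as drawn in advance, and put $w:=v_1+\dots+v_N$. The vector $w/\sqrt{N}$ has law $\gamma_{E^\perp}$. Hence, with probability $1-e^{-\Omega(n)}$,

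$$
\|w\|\le2\sqrt{N}. \tag{13}
$$

For an answered query $i$ of phase $j$, put $z_i:=h_i+\lambda_je_i$. This vector depends only on the draws of the first $j$ phases. Given those draws, $\langle z_i,v_{j+1}+\dots+v_N\rangle$ is a centered Gaussian variable. By (6), its variance is at most $2.5N/n$. Therefore

$$
\langle z_i,v_{j+1}+\dots+v_N\rangle\ge-\tfrac14 \tag{14}
$$

fails with probability at most $e^{-n/(80N)}\le n^{-3}$. There are $T\le n^2$ queries. For large $n$, we can thus fix an outcome in which no abort occurs, (13) holds, and (14) holds for every $i$.

For the current signal,

$$
\langle z_i,v_j\rangle
=\|v_j\|^2-\|P_{U_i}v_j\|^2+\lambda_j\langle e_i,P_{U_i}v_j\rangle
\ge0.9-\tfrac1{16}-\tfrac1{16}=0.775.
$$

For $r<j$, we have $z_i\perp[v_r]$, so $|\langle z_i,v_r\rangle|\le1.1\rho$. The masks lie in $E$ and are orthogonal to $w$. Combining these facts with (6), (13) and (14), we get

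$$
\langle g_i,w\rangle\ge0.775-0.25-1.1N\rho-4\rho\sqrt{N}\ge\tfrac12.
$$

The point $x^\circ:=-w/(2\sqrt{N})$ therefore lies in $B$ and satisfies

$$
\ell_i(x^\circ)\le-\frac{1}{4\sqrt{N}}\qquad\text{for all }i\le T. \tag{15}
$$

**vi. The instance.** Let $f:=\max_{i\le T}\ell_i$, and let $f'(x)$ be the slope of the first active piece at $x$. By (6), this is a $G$-Lipschitz instance.

By (10), no piece created after query $s$ is active at $x_s$. So the answers given by Algorithm 1 are exactly the answers of this fixed instance. Since the method is deterministic, it makes the same queries and produces the same output when run on the instance.

Finally, (8) and (15) give

$$
f(\bar x)-f^*\ge\ell_{k+1}(x_{k+1})-f(x^\circ)
\ge\frac{1}{5\sqrt{N}}
=\frac{GD}{2020N}
\ge\frac{GD}{5000\sqrt{k}},
$$

where we used $G=202\sqrt{N}$, $D=2$ and $N\le2\sqrt{k}$. ∎

## B Proofs of Proposition 2 and Corollaries 4–6

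**Proof of Proposition 2.** Take $Q=B$ and $x_1=0$. Obtain $x_{i+1}$ by projecting $x_i-f'(x_i)/(G\sqrt{k})$ onto $B$ and rounding each coordinate toward zero to a multiple of $1/(k\sqrt{n})$. The rounded point stays in $B$ and moves by at most $1/k$. For a minimizer $x^*$, this gives

$$
\|x_{i+1}-x^*\|^2\le\|x_i-x^*\|^2-\frac{2(f(x_i)-f^*)}{G\sqrt{k}}+\frac1k+\frac4k.
$$

Summing and using convexity, we see that $\bar x=\frac1k\sum_{i=1}^kx_i$ has error at most $3G/\sqrt{k}$. The current point and the running sum can be stored exactly in $O(n\ln(nk))$ bits. ∎

**Proof of Corollary 4.** At least one call is needed, as the two functions $\pm Gx^{(1)}$ show. If a method with $k\le cn^2/\ln^2 n$ calls has accuracy $\epsilon$, then Theorem 3 gives $k\ge(GD/(5000\epsilon))^2$. This proves the lower bound.

If $\epsilon\ge GD(\ln n)/n$, the minimum in the statement equals $G^2D^2/\epsilon^2$. Proposition 2 then gives a matching upper bound with $O(n\ln n)$ bits. ∎

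**Proof of Corollary 5.** If $L_0\ge\sigma$, apply Theorem 3 with $G=L_0/2$ and a noiseless oracle.

Otherwise, use the standard two-point argument. Center $Q$ at the origin, take $f(x)=\pm\sigma x^{(1)}/\sqrt{k}$, and add $\mathcal{N}(0,\sigma^2)$ noise to the first coordinate of the gradient. The sum of the $k$ observations is a sufficient statistic with law $\mathcal{N}(\pm\sigma\sqrt{k},\sigma^2k)$. Hence every test of the sign errs with average probability at least $\mathbb{P}(\mathcal{N}(0,1)>1)>0.15$. Use the sign of $-\bar x^{(1)}$ as the test. Whenever it errs, $f(\bar x)-f^*\ge\sigma D/(2\sqrt{k})$. ∎

**Proof of Corollary 6.** Put $r_0:=Dk^{-3/2}$ and $G:=L_\nu r_0^\nu/2$. For a $G$-Lipschitz convex function and $r:=\|y-x\|$, Young's inequality bounds the left-hand side of (3) by

$$
2Gr=L_\nu r_0^\nu r\le\frac{L_\nu}{1+\nu}r^{1+\nu}+L_\nu r_0^{1+\nu}.
$$

The last term equals $\delta_k$. It remains to apply Theorem 3 with this $G$. ∎

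## C Auxiliary Results

We use three standard facts: chi-square concentration, the spherical cap bound [16, Lemma 2.2], and the $\varepsilon$-net theorem [15].

**Lemma 7.**

*(a) For every $\alpha>0$, there is $c_\alpha>0$ such that $\mathbb{P}(|\chi_d^2-d|\ge\alpha n)\le2e^{-c_\alpha n}$ for all $0\le d\le n$.*

*(b) If $\theta$ is uniform on the unit sphere of a $d$-dimensional subspace, $\|x\|\le1$ and $s\ge0$, then $\mathbb{P}(\langle x,\theta\rangle>s)\le e^{-ds^2/2}$.*

*(c) Let $\mu$ be a probability measure on $\mathbb{R}^n$, let $K$ be a Borel set, and let $\alpha,\beta\in(0,1)$. Draw*

$$
m\ge\max\Bigl\{\frac4\alpha\log_2\frac2\beta,\ \frac{8(n+1)}{\alpha}\log_2\frac{13}{\alpha}\Bigr\}
$$

*independent samples from $\mu$. With probability at least $1-\beta$, every set $K\cap H$ of measure greater than $\alpha$, where $H$ is an open or closed half-space, contains a sample.*

**Lemma 8.** *Let $(z_1,\dots,z_r,y)$ be random vectors in $\mathbb{R}^n$, with $r<n$, whose joint law is invariant under simultaneous orthogonal transformations. Suppose that $y\perp z_1,\dots,z_r$ almost surely. If $x\in B$ is a Borel function of $Z=(z_1,\dots,z_r)$, then, for every $s\ge0$,*

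$$
\mathbb{P}\bigl(\langle x,y\rangle>s\|y\|\bigm|Z\bigr)\le e^{-(n-r)s^2/2}\qquad\text{almost surely}.
$$

*Proof.* Let $O$ be an independent Haar-distributed orthogonal matrix. Then $(OZ,Oy)$ has the same law as $(Z,y)$. Given $Z$, $y$ and $OZ$, the vector $Oy$ is uniform on the sphere of radius $\|y\|$ in $(\operatorname{span}OZ)^\perp$. Consequently, given $Z$ and $\|y\|$, the vector $y$ is uniform on the corresponding sphere in $(\operatorname{span}Z)^\perp$. This subspace has dimension at least $n-r$, so Lemma 7(b) applies. ∎

The next lemma shows that a fixed map can remove the masks only for an $e^{-\Omega(n^2)}$ fraction of subspaces. For a subspace $E$ of dimension $\lfloor n/2\rfloor$ and a Borel map $\Phi\colon(\mathbb{R}^n)^N\to B$, define

$$
p_\Phi(E):=\mathbb{P}\Bigl(\langle\Phi(v+a_1,\dots,v+a_N),v\rangle\ge\tfrac15\Bigr).
$$

Here $v\sim\gamma_{E^\perp}$, each $a_b/(100\sqrt{N})$ has law $\gamma_E$, and all these vectors are independent.

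**Lemma 9.** *There is an absolute constant $c_0>0$ such that the following holds for all sufficiently large $n$. Let $1\le N\le n/8$ and $q:=\lfloor n/10^4\rfloor$. If $E$ is a uniformly random subspace of dimension $\lfloor n/2\rfloor$, then, for every Borel $\Phi$,*

$$
\mathbb{E}\bigl[p_\Phi(E)^q\bigr]\le e^{-c_0nq}.
$$

*Proof.* **i. Reduction to repeated trials.** Put

$$
u:=\frac1N\sum_{b=1}^Na_b,\qquad \Delta_b:=a_b-u,\qquad \Delta:=(\Delta_1,\dots,\Delta_N).
$$

Given $E$, the Gaussian sample mean $u$ is independent of $\Delta$, and $u/100\sim\gamma_E$.

Draw $E$ and $\Delta$ once. Then draw $q$ conditionally independent copies $(v_i,u_i)$ of $(v,u)$. Say that trial $i$ *succeeds* if $\langle x_i,v_i\rangle\ge1/5$, where

$$
x_i:=\Phi(v_i+u_i+\Delta_1,\dots,v_i+u_i+\Delta_N).
$$

By Jensen's inequality for the average over $\Delta$,

$$
\mathbb{E}\bigl[p_\Phi(E)^q\bigr]\le\mathbb{P}(\text{all }q\text{ trials succeed}).
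$$

Let $\mathcal{F}_i$ be the $\sigma$-algebra generated by $\Delta$ and the pairs $(v_r,u_r)$ with $r<i$. It determines the outcomes of the earlier trials, but it does not include $E$. It suffices to prove that

$$
\mathbb{P}(\text{trial }i\text{ succeeds}\mid\mathcal{F}_i)\le e^{-c_0n}. \tag{16}
$$

**ii. Removing the known directions.** Define

$$
V:=\operatorname{span}\{v_1,\dots,v_{i-1}\}\subseteq E^\perp,\qquad
W:=\operatorname{span}\{\Delta_1,\dots,\Delta_N,u_1,\dots,u_{i-1}\}\subseteq E.
$$

Write

$$
v':=P_Vv_i,\qquad v'':=v_i-v',\qquad u':=P_Wu_i,\qquad u'':=u_i-u'.
$$

The vectors $v''$ and $u''$ are orthogonal to each other and to $V\oplus W$.

Given $E$ and $\mathcal{F}_i$, the variable $\frac n2\|v'\|^2$ is chi-square with at most $n/10^4$ degrees of freedom. The variable $\frac n2\|u''/100\|^2$ is chi-square with at least $\lfloor n/2\rfloor-N-q\ge n/4$ degrees of freedom. By Lemma 7(a), the inequalities

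$$
\|v'\|\le\tfrac1{20},\qquad \|v_i\|^2\le2,\qquad \|u''\|\ge50 \tag{17}
$$

hold except with conditional probability $e^{-\Omega(n)}$. The bound is uniform in $E$, so it also holds given $\mathcal{F}_i$ alone.

**iii. Using rotational invariance.** Put $z:=v''+u''$, which is nonzero almost surely. Since $v''\perp u''$, we can write

$$
v''=\frac{\|v''\|^2}{\|z\|^2}\,z+y,\qquad y\perp z,\qquad \|y\|\le\|v_i\|.
$$

Consider the list

$$
Z:=(\Delta_1,\dots,\Delta_N,\ v_1,u_1,\dots,v_{i-1},u_{i-1},\ v',u',z).
$$

It has at most $N+2q+1\le n/2$ entries, and $y$ is orthogonal to all of them. Because $E$ is uniform, the joint law of $(Z,y)$ is invariant under orthogonal transformations. Moreover, $v_i+u_i=v'+u'+z$, so $x_i$ is a Borel function of $Z$. Lemma 8 shows that

$$
\langle x_i,y\rangle\le\tfrac1{20}\|y\| \tag{18}
$$

except with probability at most $e^{-n/1600}$ given $Z$, and hence also given $\mathcal{F}_i$.

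When (17) and (18) hold, the inequality $\|z\|\ge\|u''\|$ gives

$$
\langle x_i,v_i\rangle
\le\|v'\|+\frac{\|v''\|^2}{\|z\|}+\langle x_i,y\rangle
\le\frac1{20}+\frac2{50}+\frac{\sqrt2}{20}
<\frac15.
$$

The trial then fails. This proves (16). ∎

**Lemma 10.** *There is an absolute constant $c_1>0$ such that the following holds for all sufficiently large $n$ and all $1\le N\le n/8$. For every family of at most $e^{c_1n^2}$ Borel maps $\Phi\colon(\mathbb{R}^n)^N\to B$, there is a subspace $E$ of dimension $\lfloor n/2\rfloor$ such that $p_\Phi(E)\le e^{-c_1n}$ for every map in the family.*

*Proof.* Let $E$ be uniformly random. For each $\Phi$, Markov's inequality and Lemma 9 give

$$
\mathbb{P}\bigl(p_\Phi(E)>e^{-c_0n/2}\bigr)\le e^{-c_0nq/2}\le e^{-c_0n^2/(4\cdot10^4)}.
$$

Take $c_1:=c_0/10^5$. The sum of these probabilities over the family is less than $1$, so the required subspace exists. ∎
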